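\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\para}[1]{\par\medskip\refstepcounter{equation}%
  \noindent\textit{(\theequation)\ #1}\ }

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\frM}{\mathfrak{M}}
\newcommand{\frX}{\mathfrak{X}}
\newcommand{\frY}{\mathfrak{Y}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CH}{\mathrm{CH}}
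\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\mi}{\mathrm{i}}

\begin{document}

\title{\textbf{The Newstead--Ramanan conjecture in the Chow ring,
for all reductive groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Extending work of Gieseker \cite{gies} and of Kiem and Li
\cite{kl}, Teleman and Woodward \cite{tw1} showed that a compact moduli
space of stable $G$-bundles on a curve of genus $g$, with $G$ semi-simple
of rank $\ell$, has its top $(g-1)\ell$ Chern classes zero in rational
cohomology. They asked whether this persists in algebraic $K$-theory. We
show that it does: the classes vanish in the rational Chow ring, for every
group and every parabolic structure, and compactness is not needed. In the
compact case, the next Chern class is rationally equivalent to an explicit
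positive multiple of a Prym variety.
\end{abstract}

\section*{Introduction}

Fix a smooth projective complex curve $\Sigma$ of genus $g\ge2$ and a
connected reductive group $G$, of semi-simple rank $\ell$ and central rank
$\ell^c$. Our $G$-bundles may carry parabolic structures at any number of
points, with arbitrary rational weights in the closed Weyl alcove. Write
$M$ for the stack of stable bundles of one topological type, with the
connected centre of $G$ removed from their automorphisms. This is an
orbifold (a smooth Deligne--Mumford stack), not necessarily compact; call
its dimension $d$. All Chow groups have rational coefficients, and
throughout
\[
N:=(g-1)\ell.
\]

\begin{maintheorem}\label{one}
The class $c_i(M)$ vanishes in $\CH^i(M)$ for $i>d-N-g\ell^c$.
\end{maintheorem}

\noindent For compact $M$, vanishing in rational \emph{cohomology} is the
theorem of Teleman and Woodward \cite{tw1,tw2}. Its rank $2$ case was
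conjectured by Newstead and Ramanan \cite{new,ram} and proved by Gieseker
\cite{gies}, and a rank $3$ version is due to Kiem and Li \cite{kl}.

The introduction to \cite{tw1} closes by asking whether the Grothendieck
$\gamma$-classes vanish in algebraic $K$-theory. Let $K_0(M)$ be the
Grothendieck ring of algebraic vector bundles on the orbifold, and $K(M)$
the localisation of $K_0(M)\otimes\bQ$ at the ideal of classes of rank
zero. The latter is the rational $K$-theory of coherent sheaves on the
coarse moduli space \cite{ed}. From now on, $G$ is semi-simple.

\begin{maintheorem}\label{two}
The top $N$ $\gamma$-classes of $M$ vanish in $K(M)$. When $G$ is simply
connected, they already vanish in $K_0(M)\otimes\bQ$.
\end{maintheorem}

Our method also finds the first Chern class outside this range, up to
rational equivalence. Let $T$ be a maximal torus, $\widehat T$ its
normaliser and $W$ the Weyl group. Choose a $\widehat T$-bundle on $\Sigma$
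whose associated $W$-bundle $\widetilde\Sigma\to\Sigma$ has no non-zero
monodromy invariants in $\mathrm{Lie}(T)$; a flat bundle whose monodromy is
generated by a lift of a Coxeter element is an example. The \emph{Prym
variety} $\Pi$ classifies the $\widehat T$-bundles which lift
$\widetilde\Sigma$ and have, as $G$-bundles, the topological type of $M$.
It is a compact orbifold of dimension $N$, whose coarse space is a union of
abelian varieties. Lifting the marked points to $\widetilde\Sigma$ equips
these bundles with parabolic structures, and they are semi-stable. Finally,
let $\epsilon_g(W)>0$ be the number of $g$-tuples in $W$ with no common
non-zero fixed vector in $\mathrm{Lie}(T)$.

\begin{maintheorem}\label{three}
Assume that all semi-stable bundles of the given type are stable, and let
$\iota:\Pi\to M$ be the natural map. If $W_j$ is the Weyl group of the Levi
factor of the $j$th parabolic structure, then
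\[
c_{d-N}(M)=\frac{\epsilon_g(W)}{|W|}\,\prod_j\frac{|W|}{|W_j|}\cdot
\iota_*[\Pi]\qquad\text{in }\CH_N(M).
\]
\end{maintheorem}

\noindent In particular, the range in Theorem~\ref{one} is exact in these
cases. For vector bundles of rank $r$ with fixed determinant of co-prime
degree, pulling back from $\mathrm{PGL}(r)$ gives
\[
c_{r(r-1)(g-1)}=a_{r,g}\cdot\big[\{E: E\otimes L\cong E\}\big],
\]
for any line bundle $L$ of order $r$. Here $a_{r,g}=\epsilon_g(S_r)/(r-1)!$
is the number of index $r$ subgroups in the free group of rank $g$, and we
use that the Prym variety of the cyclic cover maps onto this locus with
degree $r$ \cite{nr}. For $r=g=2$, we recover the fact that $c_2$ of an
intersection of two quadrics in $\bP^5$ is three times an elliptic quartic.

Theorems~\ref{one} and~\ref{two} are proved without any index formula.
Consider the non-zero Chern class of lowest dimension $k$, and suppose that
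$k\le N$. By induction on the rank, its pairings with test classes are
unaffected by a change of parabolic weights. This makes them invariant
under Hecke modifications. Moving the point of modification along $\Sigma$
brings in the canonical class, and a comparison of degrees forces $k=N$.
The pairings take values in the Chow groups of powers of $\Sigma$, and we
show that they detect all cycles on $M$. Prym varieties have the same Hecke
symmetry, which gives Theorem~\ref{three} up to a scalar. For that scalar
alone, we appeal to the index calculation of \cite{tw1}.

Several ingredients have precedents. Affine Weyl symmetry from Hecke
correspondences is central to \cite{tw2}, and Szenes and Trapeznikova
\cite{st} combined it with parabolic wall-crossing to prove the Verlinde
formula. Hecke operators at a moving point produce a grading operator in
the work of Hausel, Mellit, Minets and Schiffmann on Higgs bundles
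\cite{hmms}. For vector bundles, the detection of cycles goes back to
Beauville's formula for the diagonal \cite{beau}.

Rational coefficients are necessary in this generality. The compact, odd
component for $\mathrm{PGL}(2)$ has points with automorphism group
$(\bZ/2)^2$, where the tangent space contains each non-trivial character
$g-1$ times. The integral top Chern class restricts there to
$(xy(x+y))^{g-1}\neq0$ in $\bZ[x,y]/(2x,2y)$. We do not decide whether an
integral statement holds for every $G$ when the parabolic structures are
full flags.

\section{The Chern polynomial}

For a vector bundle $V$ of rank $r$, set
\[
e_u(V)=\sum\nolimits_k c_{r-k}(V)\,u^k .
\]
This is multiplicative, and it is divisible by $u^k$ just when the top $k$
Chern classes vanish. We write $e_u(M)$ in the case of the tangent bundle,
or of the relative tangent bundle when $M$ is smooth over a base $S$. If
$\pi:F\to M$ is a bundle of flag varieties of Euler characteristic $\chi$,
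then
\begin{equation}\label{flag}
e_u(F)=e_u(T_\pi)\cdot\pi^*e_u(M),\qquad \pi_*e_u(F)=\chi\cdot e_u(M).
\end{equation}
So $e_u(F)$ and $e_u(M)$ vanish to the same order at $u=0$.

\para{Change of group.}\label{group}
Each simple factor of the adjoint group of a reductive $G$ has its own
moduli of stable bundles, to which $M$ maps. The tangent bundle of $M$ is
the sum of the pull-backs of their tangent bundles and of a trivial bundle
of rank $g\ell^c$. Theorem~\ref{one} therefore follows from its semi-simple
case, and indeed from the case of simple adjoint groups.

\para{The $\gamma$-classes.}\label{gamma}
As in \cite[\S1]{tw1}, the top $k$ $\gamma$-classes of $V$ vanish if and
only if $(1+t)^k$ divides $\lambda_t(V)=\sum t^i\lambda^i(V)$. This
condition is unchanged by dualising. In terms of Chern roots,
\[
ch\,\lambda_t(V^*)=\prod\nolimits_i\big[(1+t)e^{-x_i}+(1-e^{-x_i})\big].
\]
Each monomial in the coefficient of $(1+t)^k$ involves at least $r-k$
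distinct roots. That coefficient thus lies in the ideal
$(c_{r-k},\dots,c_r)$, and its lowest term is $c_{r-k}$. Since
$ch:K(M)\to\CH^*(M)$ is an isomorphism \cite{ed}, Theorem~\ref{one} implies
the first half of Theorem~\ref{two}.

\section{Flags and walls}

Let $G$ be semi-simple, $B\supset T$ a Borel subgroup, $\Lambda$ the
lattice of co-characters of $T$ and $\frt=\Lambda\otimes\bQ$. Let $b$ be
the positive form on $\frt$ which is the basic one on each simple factor.
Fix a topological type, and call $\frM$ the stack of all $G$-bundles of
that type. Chow groups of stacks are those of \cite{eg,kr}; in infinite
type, we take the limit over open sub-stacks of finite type.

\para{Parabolic structures.}
A weight $\nu\in\frt$ in the closed fundamental alcove defines a parahoric
subgroup of $G(\!(z)\!)$, and a parabolic bundle is a torsor for the group
scheme with these subgroups at the marked points. Weight zero imposes no
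structure. We refer to \cite{bs,hein} and \cite[\S9]{tel} for stability,
and for its interpretation by the Hilbert--Mumford criterion. By a
\emph{flag} at a marked point we mean a reduction to the Iwahori subgroup.
The flags form the flag variety of the Levi factor, and each flag defines a
$T$-torsor. Parabolic bundles with one flag at each marked point are the
same as $G$-bundles with $B$-reductions there. Their stack $\frM(B)$ does
not depend on the weights.

\para{Markings.}
We must let points move and flags repeat. A \emph{marking} over $S$ is a
non-empty list of maps $x_1,\dots,x_r:S\to\Sigma$, with weights
$\nu_1,\dots,\nu_r$, of one of three kinds:
\begin{itemize}\itemsep0ex
\item[(i)] $S$ is a point, and $\nu_i=\nu_j$ whenever $x_i=x_j$;
\item[(ii)] $S=\Sigma$, every $x_j$ is the identity, and all $\nu_j$ agree;
\item[(iii)] $S=\Sigma$, each $x_j$ is constant or the identity, and all
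$\nu_j$ are zero.
\end{itemize}
Let $\frX\to S$ be the stack of semi-stable parabolic bundles, the
structure being imposed once along each distinct section. Let
$\frY\to\frX$ be the smooth projective morphism which adds one flag for
each entry in the list. A marking of kind (i) or (ii) without repetitions
will be called \emph{plain}; in that case, $\frY$ is open in the
corresponding stack $\frM(B)\to S$.

\begin{lemma}\label{git}
After a finite base change on $S$, we have $\frX=[R/H]$, where $H$ is
reductive and $R$ is smooth and quasi-projective over $S$, with a good
quotient which is projective over $S$.
\end{lemma}

\noindent Identities in rational Chow groups can be checked after such a
base change, so we suppress it.

\begin{proof}
For zero weights, this is Ramanathan's construction \cite{rmn}, which is
also available for smooth families of curves \cite{falt}. In general, pick
$e$ with all $e\nu_j\in\Lambda$, and a Galois cover
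$\Sigma'\to\Sigma\times S$, with group $\Gamma$, branched to order $e$
along the marked sections and nowhere else. In kind (ii) this is the
Kodaira--Parshin construction, which needs the base change. By \cite{bs},
semi-stable parabolic bundles give semi-stable $\Gamma$-equivariant
$G$-bundles on $\Sigma'$ of fixed local type. The resulting morphism of
stacks is finite and \'etale: it forgets the reductions, at the branch
points, to the identity components of the centralisers of the local types.

Present the stack of semi-stable bundles on $\Sigma'$ as $[R'/H']$, using a
$\Gamma$-linearised polarisation, so that $\Gamma\times H'$ acts on $R'$.
The equivariant bundles form the disjoint union of the stacks
$[R'^{\sigma}/Z(\sigma)]$, over conjugacy classes of homomorphisms
$\sigma:\Gamma\to H'$. Here $R'^\sigma$ is the fixed locus of the graph of
$\sigma$, and $Z(\sigma)$ is the centraliser. By Luna's theorem
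\cite{luna}, $R'^\sigma/\!/Z(\sigma)$ is finite over $R'/\!/H'$.
\end{proof}

\para{Flagged moduli spaces.}\label{flagged}
Through $b$ and the $T$-torsors of the flags, a vector
$\eta=(\eta_j)\in\frt^r$ defines a fractional line bundle $\cL_\eta$ on
$\frY$. We fix signs so that $\cL_\eta$ is ample over $\frX$ when each
$\eta_j$ points from $\nu_j$ into the open alcove, and we only use $\eta$
in this open convex cone. Let $\frY(\eta)\subset\frY$ be the semi-stable
locus of $\cL_\eta$, relative to $R/\!/H$. It also has a good quotient,
projective over $S$.

The \emph{co-rank} of $\eta$ is the largest co-dimension of a subspace of
$\frt$ which is spanned by co-roots and contains some sum $\sum w_j\eta_j$,
with $w_j\in W$. We call $\eta$ \emph{generic} if its co-rank is zero.

\begin{lemma}\label{levi}
Let $A$ be a torus of automorphisms of a point of $\frY(\eta)$. The bundle
and its flags reduce to the Levi subgroup $L=Z_G(A)$, and there are
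$w_j\in W$ such that the connected centre of $L$ acts on $\cL_\delta$ with
weight $b(\sum w_j\delta_j,\cdot)$, for every $\delta\in\frt^r$. The sum
$\sum w_j\eta_j$ lies in the span of the co-roots of $L$; in particular,
$\dim A\le\dim Z(L)$ is at most the co-rank of $\eta$.

The induced object for the adjoint group $L'$ of $L$ lies in a stack
$\frY'(\eta')$, for a marking of the same kind, where $\eta'_j$ is the
projection of $w_j\eta_j$.
\end{lemma}

\begin{proof}
Away from the marked points, $A$ acts on the fibres through a fixed
conjugacy class of embeddings $A\to T\subset G$, and this reduces the
bundle to $L$. At $x_j$, we can conjugate $A$ into $T$ within the parahoric
subgroup. Its centraliser there is a parahoric subgroup for $L$, whose
weight is a Weyl translate of $\nu_j$. Its centraliser in the Iwahori
subgroup of a fixed flag is an Iwahori subgroup for $L$, with the same
quotient torus. We obtain an $L$-bundle with flags, whose $j$th $T$-torsor
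is the original one twisted by some $w_j\in W$. The connected centre of $L$
acts on it by automorphisms, with the stated weights, and semi-stability
makes the weight on $\cL_\eta$ vanish. Ampleness on the flag varieties is
inherited by restriction. Finally, a destabilising reduction for $L'$, for
either the $\nu_j$ or the $\eta_j$, would induce one for $G$ with the same
Hilbert--Mumford weights.
\end{proof}

For generic $\eta$, the stabilisers of closed orbits are reductive and
contain no non-trivial torus, so $\frY(\eta)$ is an orbifold, smooth and
proper over $S$. We call it a \emph{flagged moduli space}. The behaviour of
semi-stability under small changes of linearisation \cite{thad} gives the
following properties.
\begin{itemize}\itemsep0ex
\item[(a)] Append to the marking a repeated entry or, where allowed, an
entry of weight zero, with $\eta_{r+1}$ very small. The new flagged space
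is the bundle of flags over the old one.
\item[(b)] For a plain marking, $\frY(\eta)$ is the semi-stable locus in
$\frM(B)$ for the weights $\nu_j+\varepsilon\eta_j$, with $\varepsilon>0$
small.
\item[(c)] $\frY(\eta)$ contains the whole inverse image of the stable
locus of $\frX$.
\end{itemize}

\begin{theorem}\label{main}
For every flagged moduli space $M\to S$, $e_u(M)$ is divisible by $u^N$.
\end{theorem}

\noindent This implies Theorem~\ref{one}: add a point of weight zero if
none is marked, restrict to the open subset in (c) and apply \eqref{flag}.
We prove Theorem~\ref{main} by induction on $\ell$, the case $\ell=0$ being
empty. The induction ends in \S\ref{cycles}; until then, we assume the
theorem for all groups of smaller rank.

Below, $Y$ is any smooth projective variety, and $p$ denotes the projection
to $S\times Y$.

\begin{proposition}\label{wall}
For $\kappa\in\CH^*(\frY\times Y)$, the class
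$p_*\big(e_u(\frY(\eta))\cdot\kappa\big)$ is independent of the generic
vector $\eta$, modulo $u^{N+1}$.
\end{proposition}

\begin{proof}
Vectors of co-rank two or more lie in finitely many subspaces of
co-dimension at least two. It therefore suffices to compare
$M_\pm=\frY(\eta\pm\delta)$, where $\eta$ has co-rank one, $\delta$ is
small and $\eta\pm\delta$ are generic. We use Thaddeus' master space
\cite{thad}. Let $\cN$ be a positive power of $\cL_\delta$ which is a line
bundle, and let $\cP$ be the relatively semi-stable locus of $\cO(1)$ in
\[
\bP(\cN\oplus\cN^{-1})\longrightarrow\frY(\eta).
\]
It meets the two distinguished sections in $M_+$ and $M_-$. By
Lemma~\ref{levi}, a $\bG_m$ of automorphisms in $\frY(\eta)$ is the
connected centre of a Levi subgroup of semi-simple rank $\ell-1$. It acts
non-trivially on $\cN$, because $\eta+\delta$ is generic. So it fixes only
the two poles of the fibre, and it destabilises both. Hence $\cP$ is an
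orbifold, smooth and proper over $S$.

Scaling $\cN$ defines an action of $\bG_m$ on $\cP$. Its fixed locus
consists of $M_\pm$ and of components $Z$ which avoid the two sections.
Over such a $Z$, a finite cover of $\bG_m$ acts by automorphisms of the
underlying family of bundles with flags. Lemma~\ref{levi} gives a morphism
$Z\to M':=\frY'(\eta')$, for a group $L'$ of rank $\ell-1$. The vector
$\eta'$ is generic. Indeed, for $v_j$ in the Weyl group of $L$, the sum
$\sum v_jw_j\eta_j$ has no component along the centre of $L$, so it equals
$\sum v_j\eta'_j$; and it lies in no smaller span of co-roots, since $\eta$
has co-rank one.

In $K$-theory, the restriction to $Z$ of the relative tangent bundle of
$\cP$ is the sum of $-R\Gamma(\Sigma;\mathrm{ad})$, for the parahoric
adjoint bundle, of the tangent bundles to the flag varieties, and of a
trivial line. Take the parts of weight zero. The adjoint bundle of $L$ is
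that of $L'$ plus $\cO_\Sigma$, and the last summand contributes $g-1$
trivial lines. Therefore
\[
e_u(Z)=u^g\cdot e_u(M'),
\]
which, by induction, is divisible by $u^{g+(g-1)(\ell-1)}=u^{N+1}$.

Let $z$ be the equivariant parameter. The class $\kappa$ lifts
equivariantly to $\cP\times Y$, because $\cP\to\frY$ is invariant. By the
localisation theorem \cite[\S5.3]{kr}, the sum over fixed components
\[
\sum_F p_*\Big(e_u(F)\cdot\kappa|_F\cdot\prod\nolimits_i(1+u/n_i)\Big)
\]
is the direct image of $e_u(\cP)\kappa$, hence a polynomial in $z$; the
$n_i$ are the equivariant Chern roots of the normal bundle to $F$. Expand
in $z^{-1}$ and take the coefficient of $z^{-1}$. On $M_\pm$, the class
$\kappa$ does not involve $z$, and the normal bundles are lines of opposite
weights $\pm1$. Up to an overall sign, they contribute
\[
u\cdot p_*\big(e_u(M_+)\kappa\big)-u\cdot p_*\big(e_u(M_-)\kappa\big).
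\]
On $Z$, the class $\kappa$ is polynomial in $z$, so the term $1$ of the
product contributes nothing. The contribution of $Z$ is thus divisible by
$u^{N+2}$.
\end{proof}

For a flagged moduli space $M$ of relative dimension $d$, let $k$ be the
smaller of $N$ and the order of vanishing of $e_u(M)$, and put
\[
\zeta_M:=c_{d-k}(M),\qquad \int_\zeta\kappa:=p_*(\zeta\cdot\kappa)\in
\CH^*(S\times Y).
\]

\begin{corollary}\label{indep}
The number $k$ depends only on $G$ and the topological type. For plain
markings with given sections, and $\kappa\in\CH^*(\frM(B)\times Y)$, the
class $\int_{\zeta_M}\kappa$ is independent of the weights and of $\eta$.

If $\kappa$ comes from $\frM\times Y$, let $I\in\CH^*(Y)$ be this class for
one fixed marked point. Its value for $n$ fixed points is $|W|^{n-1}I$, and
its value for the moving point is the pull-back of $I$ to $\Sigma\times Y$.
\end{corollary}

\begin{proof}
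A class on $M$ vanishes if all its pairings with classes on the stacks
$\frY\times Y$ do. To see this, take a generically finite surjection
$Y\to M$, and extend the class of its graph to $\frY\times Y$.
Proposition~\ref{wall} thus shows that $k$ and $\int_{\zeta_M}$ are
independent of $\eta$. For plain markings, a segment joining two generic
systems of weights crosses finitely many walls, and by (b) each crossing is
a change of $\eta$. This gives independence of the weights.

By (a) and \eqref{flag}, appending an entry preserves $k$, and multiplies
the integrals of classes pulled back from the old stack by the Euler
characteristic of the new flag variety. We can therefore remove repetitions
from a marking of kind (i) or (ii), and then move its weights to zero. Two
markings with zero weights, pulled back to $S=\Sigma$ if need be, both
arise by deleting entries from their concatenation, which is of kind (iii).
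All assertions follow.
\end{proof}

\para{Passage to simply connected groups.}\label{sc}
As in \eqref{group}, we may take $G$ simple and adjoint in
Theorem~\ref{main}. By Corollary~\ref{indep}, we may use a plain marking of
kind (i). The elements $z^\xi w$ of $G(\!(z)\!)$ which normalise the
Iwahori subgroup act on bundles with flags, by modification at $x_1$. They
permute the topological types transitively, and they preserve stability if
we move the weight by the matching symmetry of the alcove. For the trivial
type, the moduli space has a finite \'etale cover by that of the simply
connected group. \emph{Unless stated otherwise, $G$ is from now on simple
and simply connected.}

\section{The Hecke symmetry}

Take a plain marking. The $T$-torsor of the $j$th flag has a Chern class
$\phi_j\in\CH^1(\frM(B))\otimes\frt$. A Weyl-invariant polynomial $P$ on
$\frt$ defines a characteristic class of the universal bundle; using the
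$i$th factor of $\Sigma^m$, we get a class $P(E_i)$ on
$\frM(B)\times\Sigma^m$. The \emph{tautological ring} is generated over
$\CH^*(S\times\Sigma^m)$ by these classes and the components of the
$\phi_j$.

Single out a marked section $x$, with class $\phi$. Let $\Delta_i$ be the
divisor where the $i$th point equals $x$, and $\psi=x^*K\in\CH^1(S)$ the
pull-back of the canonical class. Note that
\begin{equation}\label{delta}
\Delta_i^2=-\psi\Delta_i,\qquad \Delta_i\cdot P(E_i)=\Delta_i\cdot P(\phi).
\end{equation}

\para{Modifications.}
Suppose that a family of bundles is reduced to $T$ on a sufficiently thick
infinitesimal neighbourhood of $x$. Twisting it along $x$ by
$\xi\in\Lambda$ has the effect
\begin{equation}\label{shift}
\phi\mapsto\phi-\xi\psi,\qquad
P(E_i)\mapsto P(E_i)+P(\phi+\xi\Delta_i)-P(\phi).
\end{equation}
Indeed, in an associated vector bundle, each local summand of weight
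$\omega$ is twisted by $\omega(\xi)\Delta_i$. Filtering by the order of the
pole shows that the Chern character changes by
$\sum_\omega e^{\omega(\phi)}(e^{\omega(\xi)\Delta_i}-1)$, and the
components of Chern characters span the invariant polynomials. By
\eqref{delta}, the $n$th iterate of \eqref{shift} is given by the same
formulae for $n\xi$. Its derivative at $n=0$ is
\begin{equation}\label{nabla}
\nabla_\xi\phi=-\xi\psi,\qquad
\nabla_\xi P(E_i)=\Delta_i\cdot\partial_\xi P(\phi).
\end{equation}

\begin{proposition}\label{hecke}
For every $\xi\in\frt$, the formulae \eqref{nabla} define a derivation of
the tautological ring, which kills $\CH^*(S\times\Sigma^m)$ and the classes
of the other flags. We have $\int_{\zeta_M}\nabla_\xi\kappa=0$ for all
tautological $\kappa$.
\end{proposition}

\begin{proof}
A simple affine root $\alpha$ defines a $\bP^1$-bundle
$\pi:\frM(B)\to\frM_\alpha$, which weakens the Iwahori structure at $x$ to
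the minimal parahoric structure of $\alpha$. On
$\CH^*(\frM(B)\times\Sigma^m)$, the operator
\[
s_\alpha\kappa=\pi^*\pi_*\big(c_1(T_\pi)\kappa\big)-\kappa
\]
is the ring automorphism which fixes classes from the base and changes the
sign of $c_1(T_\pi)$. We first show that it preserves $\int_{\zeta_M}$.

By Corollary~\ref{indep}, we may put the weight at $x$ in the interior of
the facet of $\alpha$, and all other weights inside the alcove. Repeat the
entry $x$ in the marking. The new stack is $\frY\times_{\frX}\frY$, with
projections $q_1,q_2$. By (a), both $q_1^{-1}(M)$ and $q_2^{-1}(M)$ are
flagged moduli spaces in it. Apply Proposition~\ref{wall} to $q_2^*\kappa$
and take the coefficient of $u^k$. On $q_2^{-1}(M)$ we find
$2\int_{\zeta_M}\kappa$. On $q_1^{-1}(M)$, integrating first along $q_1$,
we find $\int_{\zeta_M}(\kappa+s_\alpha\kappa)$. This proves the
invariance.

Next, we compute $s_\alpha$. Away from the diagonal of
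$\frM(B)\times_{\frM_\alpha}\frM(B)$, the two relative tangent lines are
dual to each other, so $q_1^*s_\alpha\kappa=q_2^*\kappa$ there. This open
subset is an affine line bundle under $q_1$. A pair of distinct flags
reduces the local structure group to the intersection of two adjacent
Iwahori subgroups, an extension of $T$ by a pro-unipotent group. After a
further tower of affine bundles, we thus have a reduction to $T$ near $x$,
to any desired order, which fixes both flags. None of these steps changes
the Chow groups.

For a finite root $\alpha$, the two $G$-bundles agree and the flags differ
by the reflection in $\alpha$. So $s_\alpha$ reflects $\phi$ and fixes the
other generators; these operators generate an action of $W$. For the
remaining affine root, the second bundle is the modification of the first
by $\xi=\pm\vartheta^\vee$, where $\vartheta$ is the highest root, and its
flag is reflected in $\vartheta$. Composing with that reflection gives an
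automorphism which acts by \eqref{shift} and preserves $\int_{\zeta_M}$.
The value of its $n$th power on a tautological $\kappa$ is polynomial in
$n$. Differentiating at $n=0$ proves the proposition for this $\xi$. The
Weyl conjugates of $\xi$ span $\frt$, and \eqref{nabla} is linear in $\xi$.
\end{proof}

\para{Balanced cycles.}\label{balanced}
Let $M$ have a plain marking of kind (i). We call $\zeta\in\CH_*(M)$
\emph{balanced} if it has the following two properties.
\begin{itemize}\itemsep0ex
\item[(A)] At each marked point, $\int_\zeta\nabla_\xi\kappa=0$ for all
$\xi$ and all tautological $\kappa$.
\item[(B)] For $m\ge0$ and homogeneous invariant polynomials $P_i$ of
degrees $d_i$,
\[
\Big(\sum_{i=1}^m d_i\Delta_{0i}-\ell K_0\Big)\cdot
\int_\zeta\prod_{i=1}^m P_i(E_i)=0
\quad\text{in }\CH^*(\Sigma\times\Sigma^m).
\]
\end{itemize}
The extra factor $\Sigma$ is numbered $0$, $K_0$ is its canonical class,
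and the $\Delta_{0i}$ are diagonals.

\begin{corollary}\label{isbalanced}
The cycle $\zeta_M$ is balanced.
\end{corollary}

\begin{proof}
Property (A) is Proposition~\ref{hecke}. For (B), use that proposition at
the moving point. Let $\kappa=\prod P_i(E_i)$, and write
$\phi=\sum\phi^a\xi_a$ in a basis of $\frt$. Euler's identity and
\eqref{delta} give
\begin{equation}\label{euler}
\sum\nolimits_a\nabla_{\xi_a}(\phi^a\kappa)=
\Big(\sum\nolimits_i d_i\Delta_i-\ell\psi\Big)\kappa .
\end{equation}
Integrate this identity. By Corollary~\ref{indep}, the integral of $\kappa$
for the moving point is a non-zero multiple of the pull-back of
$\int_{\zeta_M}\kappa$.
\end{proof}

\section{Cycles on $M$}\label{cycles}

In this section, $M$ has a plain marking of kind (i). Let $b(E)$ be the
characteristic class of the quadratic polynomial $b(\xi,\xi)$, and let
\[
\Theta=-\tfrac12\int_\Sigma b(E)\in\CH^1(M)
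\]
be the Chern class of the line bundle of level one.

\begin{proposition}\label{rigid}
A balanced cycle is annihilated by the classes $\phi_j$. It vanishes if its
dimension is less than $N$. A balanced cycle $\zeta$ of dimension $N$ is
determined by the number $\int_\zeta\Theta^N$.
\end{proposition}

\noindent If $k$ were less than $N$, the cycle $\zeta_M$ would be non-zero,
balanced and of dimension $k$. So $k=N$. This completes the induction, and
proves Theorem~\ref{main} and Theorem~\ref{one}. The proposition rests on
the following substitute for Poincar\'e duality.

\begin{proposition}\label{dual}
A cycle $\zeta\in\CH_*(M)$ vanishes if
$\int_\zeta f\cdot\prod_{i=1}^mP_i(E_i)$ vanishes in $\CH^*(\Sigma^m)$,
for all $m$, all invariant $P_i$ and all polynomials $f$ in the $\phi_j$.
\end{proposition}

\begin{proof}[Proof of (\ref{rigid})]
Let $\kappa=\prod_{i=1}^mP_i(E_i)$. Property (A) extends to classes with
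factors of $\Theta$, by integrating out additional copies of $\Sigma$. At
the point $x_j$, we have $\nabla_\xi\Theta=-b(\xi,\phi_j)$, and
$\nabla_\xi f=0$ because $\psi=0$. Applying (A) to $f\Theta^{a+1}\kappa$
gives
\[
(a+1)\int_\zeta b(\xi,\phi_j)f\Theta^a\kappa=
\sum_i\Delta_i\int_\zeta\partial_\xi P_i(\phi_j)\,f\Theta^{a+1}
\prod_{i'\ne i}P_{i'}(E_{i'}).
\]
There are no linear invariants, so $\partial_\xi P_i$ has no constant term.
By induction on $m$, the left side vanishes for all $\xi$, $f$ and $a\ge0$.
Proposition~\ref{dual} shows that $\phi_j\zeta=0$.

It remains to consider $\int_\zeta\kappa$, with the $P_i$ homogeneous of
degrees $d_i\ge2$. Integrating (B) over the $0$th factor yields
\[
\Big(\sum\nolimits_i d_i-2N\Big)\int_\zeta\kappa=0 .
\]
If $\int_\zeta\kappa\neq0$, then $\sum d_i=2N$, whence $m\le N$. Moreover,
the integral has co-dimension $2N-\dim\zeta$ in $\Sigma^m$, so that
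\[
2N-\dim\zeta\le m\le N .
\]
This is impossible for $\dim\zeta<N$, and then $\zeta=0$ by
Proposition~\ref{dual}.

For $\dim\zeta=N$, we must have $m=N$ and all $d_i=2$. As $G$ is simple,
each $P_i$ is a multiple of $b$. So $\zeta$ is determined by the symmetric
zero-cycle $A_N=\int_\zeta\prod_{i=1}^Nb(E_i)$ on $\Sigma^N$. Let $A_r$ be
its image in $\Sigma^r$. Integrating (B) over the last $N-r$ factors gives,
on $\Sigma\times\Sigma^r$,
\[
2(N-r)A_{r+1}=\Big(\ell K_0-2\sum\nolimits_{i\le r}\Delta_{0i}\Big)A_r
\qquad(0\le r<N).
\]
Hence $A_N$ is determined by $A_0=(-2)^N\int_\zeta\Theta^N$.
\end{proof}

\para{The motive.}
With rational coefficients, the calculus of correspondences applies to the
compact orbifold $M$, whose motive is a summand of that of a smooth
projective variety. A Chow motive is \emph{of abelian type} if it is a
summand of a sum of Tate twists of motives of abelian varieties. This class
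contains curves, and is closed under products.

\begin{lemma}\label{abelian}
The motive of $M$ is of abelian type.
\end{lemma}

\begin{proof}
We use Drinfeld's compactification of $\Bun_B$ \cite[\S\S1.2, 6.1]{bg}. Its
part of any fixed degree is representable and proper over $\frM$. It is
stratified by stacks $\Bun_B^{e}\times D$, where $e$ is a degree and $D$ a
product of symmetric powers of $\Sigma$. Every bundle has a $B$-reduction,
there are countably many degrees, and $M$ is irreducible. So for some
degree, base change gives a proper surjection $Q\to M$. Refine its
stratification by the Bruhat positions of the flags with respect to the
$B$-reduction. We get finitely many smooth strata $Q_a$, each open in a
tower of affine bundles over some $\Bun_B^e\times D$.

The stack of $B$-bundles of degree $e$ with a $T$-reduction over a large
effective divisor $D_0$ is a tower of affine bundles over $\Bun_B^e$. It is
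also one over $\Bun_T^e\cong J^\ell\times BT$, where $J$ is the Jacobian:
the successive fibres are the spaces $H^1(\Sigma;L_\alpha(-D_0))$ for the
root line bundles $L_\alpha$, whose twists have no sections. Put
$X_a=J^\ell\times D$. By homotopy invariance and excision,
$\CH^*(Q_a\times M)$ is spanned by pull-backs from $X_a\times M$,
multiplied by monomials in Chern classes of line bundles on $Q_a$.

Choose a smooth projective variety $Y_a$, with a generically finite
surjection to the closure of $Q_a$, on which the map to $X_a$ extends.
Extend the line bundles to $Y_a$ as well. The spanning classes then make
sense on $Y_a\times M$, and their direct images in $Q\times M$ restrict on
$Q_a\times M$ to a fixed non-zero multiple of the original ones. By
excision and induction on the strata, these direct images span
$\CH_*(Q\times M)$, which surjects onto $\CH_*(M\times M)$. In particular,
the diagonal of $M$ is a sum of correspondences that factor through the
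$X_a$. So the motive of $M$ is a summand of a sum of twists of their
motives.
\end{proof}

\begin{proof}[Proof of (\ref{dual})]
The ring $H^*(M;\bQ)$ is generated by the $\phi_j$ and the K\"unneth
components of the classes $P(E)$; see \cite{ab} and \cite[\S2]{tw1}.
Finitely many of our test classes therefore define a morphism $\tau$, from
a sum of twisted motives of powers of $\Sigma$ to the motive of $M$, which
is surjective on cohomology.

We now use a standard lifting argument, cf.~\cite{vial}. Homological and
numerical equivalence agree on complex abelian varieties \cite{lieb}, and
numerical motives are semi-simple \cite{jan}. By Lemma~\ref{abelian}, there
is thus a morphism $\sigma$ with $\tau\sigma$ homologous to the identity.
Homologically trivial endomorphisms of a motive of abelian type are
nilpotent \cite[Prop.~7.5]{kim}, so $\tau\sigma$ is invertible. The
transpose of $\tau$ is then split injective, and in particular injective on
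Chow groups. Its components are the integrals in the statement.
\end{proof}

\para{Proof of Theorem~\ref{two}.}
After \eqref{gamma}, only the second assertion is left; here $G$ is simply
connected, but need not be simple. Assume first that $M$ is a flagged
space as above. By \cite{toen,ed}, $K_0(M)\otimes\bC$ is isomorphic to the
complex Chow ring of the inertia stack, by the map which sums the Chern
characters of the eigenbundles, weighted by their eigenvalues. On a
component $I$ of the inertia stack, the image of $\lambda_t(T^*M)$ is a
polynomial multiple of $ch\,\lambda_t(T^*I)$.

The automorphism carried by a point of $I$ lies in the conjugacy class of
some $s\in T$, and reduces the bundle and its flags to the centraliser
$G_s$. This group has rank $\ell$. It is connected, since $G$ is simply
connected, and semi-simple, since its centre acts by automorphisms. Weyl
translates of our weights lie in open alcoves of $G_s$, and the reduced
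bundle is stable for them, because its parabolic reductions induce ones for
$G$ of the same degree. So $I$ maps to a moduli space of stable
$G_s$-bundles, and its tangent bundle is pulled back from there. By
Theorem~\ref{one} for $G_s$ and \eqref{gamma}, $(1+t)^N$ divides
$ch\,\lambda_t(T^*I)$. It therefore divides $\lambda_t(T^*M)$ in
$K_0(M)\otimes\bQ[t]$.

For general weights, restrict to the flag bundle $\pi:F\to M$ in (c). As in
\cite[\S2]{tw1}, $\pi_*\lambda_t(T^*F)$ is $\lambda_t(T^*M)$ times the
$\chi_t$-genus of the fibre. That polynomial does not vanish at $t=-1$,
and the theorem follows. \qed

\section{The Prym variety}

We turn to Theorem~\ref{three}. Adding a point of weight zero if necessary,
we have $n\ge1$ marked points. By (c), the flagged moduli space is a flag
bundle over $M$, with fibre of Euler characteristic $\prod|W_j|$. In view
of \eqref{flag}, it suffices to prove that
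\begin{equation}\label{goal}
c_{d-N}(M)=|W|^{n-1}\epsilon_g(W)\cdot\iota_*[\Pi]
\end{equation}
when $M$ is itself flagged, with a plain marking of kind (i). The formation
of $\Pi$ commutes with products of groups, with base change along central
isogenies and with the modifications in \eqref{sc}. So we may again assume
that $G$ is simple and simply connected.

View $\Lambda$ as a local system on $\Sigma$, by means of
$\widetilde\Sigma$. Then $\Pi$ is a torsor for the stack of bundles under
the twisted torus $\Lambda\otimes\bG_m$. Since there are no invariants, the
exponential sequence shows that $\Pi$ has $|H^2(\Sigma;\Lambda)|$
components, that its automorphism groups are
$H^1(\Sigma;\Lambda)_{\mathrm{tors}}$, and that each component has as
coarse space the $N$-dimensional complex torus
$H^1(\Sigma;\Lambda\otimes\bR)/H^1(\Sigma;\Lambda)$.

A bundle in $\Pi$, pulled back to a component of $\widetilde\Sigma$,
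reduces to $T$ together with all its flags. The parabolic degree of this
$T$-bundle is a monodromy-invariant vector in $\frt$, hence zero. The
adjoint bundle is then a sum of parabolic line bundles of degree zero, so
the original bundle is semi-stable. This defines $\iota:\Pi\to M$.

\begin{proposition}\label{prym}
The cycle $\iota_*[\Pi]$ is balanced, and
$\int_\Pi\Theta^N/N!=(\det b)^{g-1}$, the determinant being taken in a
basis of $\Lambda$.
\end{proposition}

\begin{proof}
A point of $\widetilde\Sigma$ above $x\in\Sigma$ reduces every bundle in
$\Pi$ to $T$ on the formal neighbourhood of $x$. Twisting there by
$\xi\in\Lambda$ is an automorphism of $\Pi\times\widetilde\Sigma$ over
$\widetilde\Sigma$. It acts on tautological classes by \eqref{shift}, and
it preserves integration along $\Pi$. Differentiating, we see that the
integral of $\nabla_\xi\kappa$ vanishes. At the chosen lifts of the marked
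points, this argument gives (A). At the moving point, \eqref{euler} gives
the pull-back of (B) to $\widetilde\Sigma\times\Sigma^m$, and so (B)
itself.

On each component of $\Pi$, the cohomology class of $\Theta$ is the
polarisation defined by $b$ and the cup product on $H^1(\Sigma;\Lambda)$.
Let $\mathrm{Pf}$ be its Pfaffian, and put $v=|H^2(\Lambda)|$,
$v'=|H^1(\Lambda)_{\mathrm{tors}}|$. The integral we seek is
$\mathrm{Pf}\cdot v/v'$. Embed $\Lambda$ in its dual $\Lambda^*$ by $b$.
By Poincar\'e duality, $|H^1(\Lambda^*)_{\mathrm{tors}}|=v$,
$|H^2(\Lambda^*)|=v'$, and the map $H^1(\Lambda)\to H^1(\Lambda^*)$ has
index $\mathrm{Pf}^2$ on the torsion-free quotients. The finite local
system $C=\Lambda^*/\Lambda$ has order $\det b$, and its long exact
sequence gives
\[
(\det b)^{2g-2}=\frac{|H^1(C)|}{|H^0(C)|\,|H^2(C)|}
=\mathrm{Pf}^2\cdot\frac{v}{v'}\cdot\frac{v}{v'}. \qedhere
\]
\end{proof}

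\noindent Both sides of \eqref{goal} are now known to be balanced. By
Proposition~\ref{rigid}, we need only compare their degrees, and by
Corollary~\ref{indep} we may do so for $n=1$, with any generic weight.

\section{The multiplicity}

The following calculation completes the proof of Theorem~\ref{three}.

\begin{proposition}\label{number}
For one marked point, with generic weight $\mu$,
\[
\int_M c_{d-N}(M)\,\Theta^N/N!=\epsilon_g(W)\,(\det b)^{g-1}.
\]
\end{proposition}

\para{The index formula.}
We recall what we need from \cite[\S\S2--4]{tw1}. Fix a character $\omega_0$
of $T$, let $h$ be large and sufficiently divisible, and let
$\cL_{h,\omega}$ be the line bundle of level $h$ and weight
$\omega=hb(\mu,\cdot)+\omega_0$. The index over $M$ then agrees with that
over $\frM(B)$, and
\[
\Ind\big(M;\lambda_t(T^*M)\otimes\cL_{h,\omega}\big)=
(1+t)^N\sum_{f_t}\det{}^{g-1}H(f_t)\cdot R(f_t)\cdot e^\omega(f_t).
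\]
The sum runs over a finite set of points $f_t\in T$. The factor $R$ is a
product of ratios $(1+te^\alpha)/(1-e^\alpha)$ for roots $\alpha$, and $H$
is a bilinear form, whose determinant we take in a basis of $\Lambda$. Let
$F_h\subset T$ be the kernel of the isogeny defined by $hb$, of order
$h^\ell\det b$. As $t\to-1$, the following holds.
\begin{itemize}\itemsep0ex
\item The $f_t$ converge to points of $F_h$. Each $f\in F_h$ is reached
once from every adjacent alcove, that is, $|W_f|$ times, where $W_f$ is its
stabiliser.
\item $R(f_t)$ tends to $1$.
\item $H(f_t)$ tends to the Hessian, at a critical point, of
\[
V(\xi)=\tfrac h2\,b(\xi,\xi)-\sum\nolimits_\beta\log|\beta(\xi)|,
\]
where $\beta$ ranges over the roots with $e^\beta(f)=1$.
\end{itemize}
As $G$ is simply connected, the reflections in these roots generate $W_f$.
The next lemma is known from Calogero--Moser systems \cite{cs}.

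\begin{lemma}
At a critical point, the Hessian of $V$ has determinant $|W_f|\cdot|F_h|$.
\end{lemma}

\begin{proof}
Use the metric $hb$ to define gradients and to view the Hessian $H$ as an
endomorphism. We must show that its determinant is $|W_f|$. Let
$P_1,\dots,P_\ell$ be basic invariants of $W_f$ on $\frt$, of degrees
$d_1\le\dots\le d_\ell$. Then
\[
\langle\grad V,\grad P_i\rangle=d_iP_i-P_i',\qquad
P_i'=\sum\nolimits_\beta\beta(\grad P_i)/\beta,
\]
and $P'_i$ is an invariant polynomial of degree $d_i-2$. Differentiating at
the critical point gives $H(\grad P_i)=d_i\grad P_i-\grad P'_i$. That point
lies on no reflecting hyperplane, so the $\grad P_i$ form a basis. In this
basis, $H$ is triangular with diagonal entries $d_i$, whose product is
$|W_f|$.
\end{proof}

\begin{proof}[Proof of (\ref{number})]
For $\mathbf w\in W^g$, let $T^{\mathbf w}$ be the subgroup fixed by all
entries. Since $|W_f|^g$ counts the tuples which fix $f$, we have
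\begin{equation}\label{limit}
\lim_{t\to-1}\frac{\Ind\big(M;\lambda_t(T^*M)\otimes\cL_{h,\omega}\big)}
{(1+t)^N}=|F_h|^{g-1}\sum_{\mathbf w\in W^g}\
\sum_{f\in F_h\cap T^{\mathbf w}}e^\omega(f).
\end{equation}
When $T^{\mathbf w}$ is infinite, choose a non-zero $\xi\in\Lambda$ fixed
by $\mathbf w$. We may take $\mu$ with $b(\mu,\xi)\notin\bZ$ for these
finitely many $\xi$. For large $h$, the character $e^\omega$ is then
non-trivial on $\exp(2\pi\mi\xi/h)\in F_h\cap T^{\mathbf w}$, so the inner
sum vanishes. For the other $\epsilon_g(W)$ tuples, $T^{\mathbf w}$ is
finite, and for divisible $h$ the inner sum is
$\sum_{f\in T^{\mathbf w}}e^{\omega_0}(f)$.

We must still separate the contributions of non-trivial automorphisms to
the index. The automorphism groups of $M$ embed in $T$, through their
action on the $T$-torsor of the flag. Let $\Xi\subset T$ be a finite set
containing their images and all the finite groups $T^{\mathbf w}$. Choose a
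linear combination $U$ of characters $e^{\omega_0}$ which agrees, to order
$d$, with $1$ at the identity and with $0$ at the other points of $\Xi$.
Form the same combination of the identities \eqref{limit}. On the right, we
get
\[
\epsilon_g(W)\,|F_h|^{g-1}=\epsilon_g(W)\,(\det b)^{g-1}h^N .
\]
On the left, only the identity sector survives in the orbifold
Riemann--Roch formula \cite{toen,ed}. By \eqref{gamma} and
Theorem~\ref{one}, it gives
\[
\int_M c_{d-N}(M)\cdot(1+\text{higher terms})\cdot
\exp c_1\big(\cL_{h,hb(\mu,\cdot)}\big),
\]
with higher terms independent of $h$. The last Chern class is $h\Theta$
plus a linear form in $\phi$, and that linear form annihilates
$c_{d-N}(M)$ by Proposition~\ref{rigid}. Comparing coefficients of $h^N$
finishes the proof.
\end{proof}

{\small
\begin{thebibliography}{99}\itemsep0ex

\bibitem{ab} M.F.~Atiyah, R.~Bott: The Yang--Mills equations over Riemann
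surfaces. \textit{Philos. Trans. Roy. Soc. London A} \textbf{308} (1983).

\bibitem{bs} V.~Balaji, C.S.~Seshadri: Moduli of parahoric
$\mathcal G$-torsors on a compact Riemann surface. \textit{J. Algebraic
Geom.} \textbf{24} (2015).

\bibitem{beau} A.~Beauville: Sur la cohomologie de certains espaces de
modules de fibr\'es vectoriels. In: \textit{Geometry and analysis (Bombay,
1992)}, Tata Institute, 1995.

\bibitem{bg} A.~Braverman, D.~Gaitsgory: Geometric Eisenstein series.
\textit{Invent. Math.} \textbf{150} (2002).

\bibitem{cs} E.~Corrigan, R.~Sasaki: Quantum versus classical integrability
in Calogero--Moser systems. \textit{J. Phys. A} \textbf{35} (2002).

\bibitem{ed} D.~Edidin: Riemann--Roch for Deligne--Mumford stacks. In:
\textit{A celebration of algebraic geometry}, Clay Math. Proc. \textbf{18},
2013.

\bibitem{eg} D.~Edidin, W.~Graham: Equivariant intersection theory.
\textit{Invent. Math.} \textbf{131} (1998).

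\bibitem{falt} G.~Faltings: Stable $G$-bundles and projective connections.
\textit{J. Algebraic Geom.} \textbf{2} (1993).

\bibitem{gies} D.~Gieseker: A degeneration of the moduli space of stable
bundles. \textit{J. Differential Geom.} \textbf{19} (1984).

\bibitem{hmms} T.~Hausel, A.~Mellit, A.~Minets, O.~Schiffmann: $P=W$ via
$\mathcal H_2$. arXiv:2209.05429.

\bibitem{hein} J.~Heinloth: Hilbert--Mumford stability on algebraic stacks
and applications to $\mathcal G$-bundles on curves. \textit{\'Epijournal
G\'eom. Alg\'ebrique} \textbf{1} (2017).

\bibitem{jan} U.~Jannsen: Motives, numerical equivalence, and
semi-simplicity. \textit{Invent. Math.} \textbf{107} (1992).

\bibitem{kl} Y.-H.~Kiem, J.~Li: Vanishing of the top Chern classes of the
moduli of vector bundles. \textit{J. Differential Geom.} \textbf{76}
(2007).

\bibitem{kim} S.-I.~Kimura: Chow groups are finite dimensional, in some
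sense. \textit{Math. Ann.} \textbf{331} (2005).

\bibitem{kr} A.~Kresch: Cycle groups for Artin stacks. \textit{Invent.
Math.} \textbf{138} (1999).

\bibitem{lieb} D.~Lieberman: Numerical and homological equivalence of
algebraic cycles on Hodge manifolds. \textit{Amer. J. Math.} \textbf{90}
(1968).

\bibitem{luna} D.~Luna: Adh\'erences d'orbite et invariants.
\textit{Invent. Math.} \textbf{29} (1975).

\bibitem{nr} M.S.~Narasimhan, S.~Ramanan: Generalised Prym varieties as
fixed points. \textit{J. Indian Math. Soc.} \textbf{39} (1975).

\bibitem{new} P.E.~Newstead: Characteristic classes of stable bundles of
rank 2 over an algebraic curve. \textit{Trans. Amer. Math. Soc.}
\textbf{169} (1972).

\bibitem{ram} S.~Ramanan: The moduli spaces of vector bundles over an
algebraic curve. \textit{Math. Ann.} \textbf{200} (1973).

\bibitem{rmn} A.~Ramanathan: Moduli for principal bundles over algebraic
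curves, I and II. \textit{Proc. Indian Acad. Sci. Math. Sci.} \textbf{106}
(1996).

\bibitem{st} A.~Szenes, O.~Trapeznikova: The parabolic Verlinde formula:
iterated residues and wall-crossings. arXiv:2112.15149.

\bibitem{tel} C.~Teleman: The quantization conjecture revisited.
\textit{Ann. of Math.} \textbf{152} (2000).

\bibitem{tw1} C.~Teleman, C.T.~Woodward: The Newstead--Ramanan conjecture
for Chern classes. arXiv:math/0512486.

\bibitem{tw2} C.~Teleman, C.T.~Woodward: The index formula for the moduli
of $G$-bundles on a curve. \textit{Ann. of Math.} \textbf{170} (2009).

\bibitem{thad} M.~Thaddeus: Geometric invariant theory and flips.
\textit{J. Amer. Math. Soc.} \textbf{9} (1996).

\bibitem{toen} B.~To\"en: Th\'eor\`emes de Riemann--Roch pour les champs de
Deligne--Mumford. \textit{$K$-Theory} \textbf{18} (1999).

\bibitem{vial} C.~Vial: Remarks on motives of abelian type.
arXiv:1112.1080.

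\end{thebibliography}
}

\end{document}
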